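\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\WW}{\mathcal W}
\newcommand{\bb}{\mathbf b}
\newcommand{\sss}{\mathbf s}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}

\title{On the universality of satellite bifurcations of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lomonaco and Petersen compared the satellite copies $\mathrm M_{p/q}$ of the Mandelbrot set through the relation between the two multipliers which meet at the root. They showed that copies with different denominators are quasi-conformally incompatible. But how does this relation depend on $p/q$? We prove that, after rescaling, it depends asymptotically only on the last entries of the continued fraction of $p/q$. No restriction is placed on the entries. In particular the center, the conformal radius and the Carath\'eodory shape of the satellite component $H_{p/q}$, as well as the r\'esidu it\'eratif at its root, obey universal scaling laws. Such laws were known for rotation numbers of periodic type and of high type. The proof combines the recent rigidity theorem of Dudko, Lim and Lyubich for neutral polynomials with a sharp lower bound for multipliers, opposite in direction to the Yoccoz inequality.
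\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We work in the logistic family $P_\lambda(z)=\lambda z+z^2$, with critical value $v=-\lambda^2/4$. The unit disk $\D$ is a hyperbolic component of this family. At each root of unity $\omega_{p/q}=e^{2\pi ip/q}$, $q\ge2$, a satellite hyperbolic component $H_{p/q}$ of period $q$ is attached to it. This is the principal component of a satellite copy $\mathrm M_{p/q}$ of the Mandelbrot set. Any two such copies are related by the Douady--Hubbard homeomorphism $\xi:\mathrm M_{p/q}\to\mathrm M_{P/Q}$, which preserves the multipliers of attracting cycles \cite{DH}.

Lomonaco and Petersen proved that $\xi$ is not quasi-conformal when $q\ne Q$ \cite{LP1}, and later that it is when $q=Q$ \cite{LP2}. The first result rests on the relation between $\Lambda=q\log\lambda-2\pi ip$ and the multiplier $\rho$ of the attracting cycle for $\lambda\in H_{p/q}$:
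\begin{equation}\label{LP}
q\Lambda(\rho)=-\Log\rho-\frac{\Res_{p/q}}{q}\,(\Log\rho)^2+\cdots\qquad(\rho\to1).
\end{equation}
Here $\Res_{p/q}$ is the r\'esidu it\'eratif of $P^q_{\omega_{p/q}}$ at $0$. The first term is the $N^2$-law of Mandelbrot and Guckenheimer--McGehee \cite{GM}. It singles out the coordinate
\[
t=q\Lambda=q^2\,(\log\lambda-2\pi ip/q),
\]
where we take the branch on $\C\setminus[0,\infty[$ which vanishes at the root.

The question is how the rest of \eqref{LP}, and with it the rescaled component, depends on $p/q$. The renormalization picture which grew out of the numerical work of the 1980s (see e.g.\ \cite{W,CM}) predicts \emph{parameter universality}: only the end of the continued fraction of $p/q$ should matter. Scaling laws of this kind have been proved in the two regimes where renormalization is known to be hyperbolic. For periodic continued fractions they are due to Dudko, Lyubich and Selinger \cite{DLS}, with further results in \cite{DL}. For large entries they are due to Cheraghi and Shishikura \cite{CS}. For arbitrary entries, Dudko, Lim and Lyubich \cite{DLL} have recently proved universality in the dynamical plane for $|\lambda|=1$, and they announce hyperbolicity as future work. We prove parameter universality of the satellite components for arbitrary entries.

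We use nearest integer continued fractions. For an irrational $\theta=x_0$ in $]-\frac12,\frac12[$ write
\[
-1/x_{j-1}=b_j+x_j,\qquad b_j=b_j(\theta)\in\Z,\quad |x_j|<\tfrac12 .
\]
Then $|b_j|\ge2$, a letter $2$ is followed by a negative letter, and a letter $-2$ by a positive one. Words obeying these rules are called \emph{admissible}. Modulo $1$, every non-integer rational is the value
\[
p/q=-1/\big(b_1-1/(b_2-\cdots-1/b_n)\big)
\]
of an admissible word, and we always think of $p/q$ as given with such a word. Let $\WW$ be the compact space of admissible left-infinite words $\bb=(\dots,b_{-1},b_0)$, in which we also allow the letters $\pm\infty$. We write $p/q\to\bb$ if $n\to\infty$ and, for each $j\ge0$, the letter $b_{n-j}$ of $p/q$ tends to the letter $b_{-j}$ of $\bb$.

The theorem also covers an infinite tree of components inside $\mathrm M_{p/q}$. For a list $\sss=(r_1/s_1,\dots,r_l/s_l)$ of irreducible rationals, let $H^\sss_{p/q}$ be the component reached from $H_{p/q}$ by successive satellite bifurcations with these internal angles. The empty list gives $H_{p/q}$ itself. Let $t^\sss_{p/q}(\rho)$ be the $t$-coordinate of the parameter in $H^\sss_{p/q}$ with multiplier $\rho\in\D$.

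\begin{theorem}\label{main}
There is an absolute constant $\kappa>0$ with the following property. Let $U=\D\cup\{e^w:|w|<\kappa\}$, and let $\sss$ be a possibly empty list with $0<|2\pi r_a/s_a|\le\kappa/2$ for all $a$. Then all the maps $t^\sss_{p/q}$ extend holomorphically to $U$, and for every $\bb\in\WW$ the limit
\[
t^\sss_\bb=\lim_{p/q\to\bb}t^\sss_{p/q}
\]
exists locally uniformly on $U$. It is univalent on $\D$ and depends continuously on $\bb$.
\end{theorem}

Since $\xi$ sends $t^\sss_{p/q}(\rho)$ to $t^\sss_{P/Q}(\rho)$, the rescaled Douady--Hubbard map is close to the identity on compact parts of these components as soon as $p/q$ and $P/Q$ have a long common ending. For the empty list we drop the superscript and obtain:

\begin{corollary}\label{laws}
(a) There are continuous functions $\mathfrak c,\mathfrak r,\mathfrak a$ on $\WW$, with $\re\mathfrak c>0$, $\mathfrak r>0$ and $\re\mathfrak a\ge1/4$, such that as $p/q\to\bb$
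\begin{align*}
\text{center of }H_{p/q}&=\omega_{p/q}\big(1+(\mathfrak c(\bb)+o(1))/q^2\big),\\
\text{conformal radius of $H_{p/q}$ at its center}&=(\mathfrak r(\bb)+o(1))/q^2,\\
\Res_{p/q}&=(\mathfrak a(\bb)+o(1))\,q .
\end{align*}
(b) There is $\kappa'>0$, and for every $\eta>0$ there is $n$, with the following property. If the last $n$ letters of $p/q$ and $P/Q$ agree, then the hyperbolic distance in the right half-plane between $t_{p/q}(\rho)$ and $t_{P/Q}(\rho)$ is less than $\eta$. This holds for $|\rho|\le1-\eta$, and for all $\rho\in\overline\D$ with $0<|\rho-1|\le\kappa'$.
\end{corollary}

Part (b) contrasts with the obstruction of \cite{LP1}: for $q\neq Q$ the distance between $t_{p/q}/q$ and $t_{P/Q}/Q$ tends to infinity as $\rho\to1$ along the unit circle.

Our method gives no rate of convergence, and it does not reach the whole copy, nor all of $\partial H_{p/q}$. The renormalization picture suggests the following, which we do not prove.

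\begin{conjecture}
In the coordinates $t$, the map $\xi$ is uniformly within $Ce^{-cn}$ of the identity on all of $\mathrm M_{p/q}$, where $n$ is the length of the common ending of $p/q$ and $P/Q$.
\end{conjecture}

The idea of the proof is to replace hyperbolicity of renormalization by analytic continuation in the parameter. The theorem of \cite{DLL} implies that ratios of differences of postcritical points are universal on the unit circle. These ratios are rational functions of $\lambda$, and they omit $0,1,\infty$ as long as no two of the points collide. We show that there is no such collision within distance of order $q^{-2}$ from $\omega_{p/q}$. Montel's theorem and the identity theorem then carry universality from the circle into $H_{p/q}$, where the multiplier can be read off from the ratios.

The main work is to keep postcritically finite and parabolic parameters away from the root at this scale. For parabolic parameters of period $q$, Buff and Ch\'eritat \cite{BC} obtained the distance $q^{-3}$ from the Yoccoz inequality. As they do, we view the dynamics from the periodic point in the hyperbolic metric of the complement of a dynamically defined set. The principle that pulling back shortens curves is Thurston's.

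\section{Outline of the Proof of the main Theorem}

For $j\ge0$ define the scaling ratios
\[
R^q_j(\lambda)=\frac{P_\lambda^{jq}(v)-v}{P_\lambda^{q}(v)-v}.
\]
In \cite{DLL} the rescaled limits, about the critical value, of the iterates of neutral quadratic polynomials are called neutral cascades. Theorem B of that paper asserts that two cascades with the same combinatorics are affinely conjugate. The combinatorics records the orientation and the return time at each level, with $\infty$ allowed, and is thus a recoding of our letters. We need only what this says about the orbit of the critical value under one generator of the cascade.

\begin{theorem}[Dudko--Lim--Lyubich]\label{rigid}
Let $\theta_k$ be irrational and $n_k\to\infty$. Suppose that for every $h\in\Z$ the letter $b_{n_k+h}(\theta_k)$ converges in $\Z\cup\{\pm\infty\}$. Let $q_k$ be the denominator of the value of the first $n_k$ letters of $\theta_k$. Then for every $j$ the ratio $R_j^{q_k}(e^{2\pi i\theta_k})$ converges, and its limit depends only on $j$ and on the limiting bi-infinite word.
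\end{theorem}

This is our only input from renormalization theory, and it is used only in Proposition~\ref{unique}. To leave the unit circle we prove the following inequality.

\begin{theorem}\label{reverse}
There is an absolute constant $c>0$ with the following property. Let $P$ be a quadratic polynomial such that either
\begin{itemize}
\item[(i)] the orbit of the critical value is finite and has $n$ points, or
\item[(ii)] there is a parabolic cycle whose immediate basin has $n$ components.
\end{itemize}
Then the multiplier $\mu$ of any repelling cycle of exact period $m$ satisfies
\[
\log|\mu|\ge c\,\min(1,m/n)^2 .
\]
\end{theorem}

The exponent is sharp: for $\lambda=e^{2\pi i/n}$ the second fixed point of $P_\lambda$ has multiplier $2-\lambda$, and $\log|2-\lambda|\sim4\pi^2/n^2$.

Theorem~\ref{reverse} makes the expansion \eqref{LP} uniform, for bifurcations from cycles of any period. Suppose that $w\mapsto\lambda(w)$ is holomorphic on an open set $W\subset\C$, and that $P_{\lambda(w)}$ has a holomorphically moving \emph{marked cycle} of exact period $m$ and multiplier $e^w$. Let $r/s$ be irreducible with $s\ge2$, put
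\[
\tau=s^2(w-2\pi ir/s),
\]
and suppose that $W$ contains the disk $|\tau|<1$.

\begin{proposition}\label{step}
There are absolute constants $c_0,\kappa\in\,]0,1[$ and $C$ such that in this situation:

(a) For $N\ge1$ and $|\tau|<c_0/N^2$, the points $P_{\lambda(w)}^j(v)$, $0\le j\le Nms$, are distinct.

(b) The cycle of period $ms$ which bifurcates from the marked cycle at $\tau=0$ moves holomorphically over $0<|\tau|<c_0$. Its multiplier is $e^{L(\tau)}$, where $L$ is holomorphic for $|\tau|<c_0$ and $|L(\tau)+\tau|\le C|\tau|^2$. Moreover $L$ has an inverse branch $\sigma:\D(0,\kappa)\to\D(0,c_0)$ fixing $0$.
\end{proposition}

This defines the constant $\kappa$ of Theorem~\ref{main}. From now on we fix a list $\sss$ as in that theorem.

\begin{corollary}\label{normal}
The maps $t^\sss_{p/q}$ extend holomorphically to $U$ and form a locally bounded family there. Every limit is univalent on $\D$.
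\end{corollary}

Next, the multiplier of an attracting cycle is uniformly determined by the scaling ratios.

\begin{proposition}\label{read}
Let $K\subset\D\setminus\{0\}$ be compact. Consider all quadratic polynomials $P$ with an attracting cycle, of any exact period $m$, whose multiplier $\rho$ lies in $K$. Put $v_j=P^{jm}(v)$. Then for any three distinct indices the ratio $(v_a-v_b)/(v_a-v_c)$ stays in a compact subset of $\C\setminus\{0,1\}$. Moreover, uniformly in $P$,
\[
\frac{v_{j+2}-v_{j+1}}{v_{j+1}-v_j}\longrightarrow\rho\qquad\text{as }j\to\infty .
\]
\end{proposition}

Combining these with Theorem~\ref{rigid} we obtain:

\begin{proposition}\label{unique}
If $p_k/q_k\to\bb$ and $P_k/Q_k\to\bb$, and if $t^\sss_{p_k/q_k}$ and $t^\sss_{P_k/Q_k}$ both converge on $U$, then their limits are equal.
\end{proposition}

Theorem~\ref{main} now follows. Every $\bb\in\WW$ is a limit of finite admissible words, and along any such sequence the maps $t^\sss_{p/q}$ converge to one and the same limit, by Corollary~\ref{normal} and Proposition~\ref{unique}. For continuity let $\bb_k\to\bb$. Choose $p_k/q_k$ so close to $\bb_k$ that $p_k/q_k\to\bb$ and $t^\sss_{p_k/q_k}-t^\sss_{\bb_k}\to0$. Then $t^\sss_{\bb_k}\to t^\sss_\bb$.

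\section{Proofs}

\subsection{Notation and classical results}\label{classical}

The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. We write $a\asymp b$ if $c\le a/b\le C$. Hyperbolic metrics have curvature $-1$, and $\HH$ is the upper half-plane.

A quadratic polynomial has at most one non-repelling cycle, and at most one cycle of attracting petals. If it is postcritically finite, then all its cycles are repelling or superattracting. The multiplier maps each of our hyperbolic components conformally onto $\D$. See \cite{CG,Mi}.

Besides the theorems of Koebe, Montel and Schottky we use two facts from function theory.

\emph{Julia's lemma.} Let $G$ be a holomorphic self-map of $\D$ or $\HH$. Suppose $\zeta_k$ tends to a boundary point $\zeta$ and the hyperbolic distance from $\zeta_k$ to $G(\zeta_k)$ tends to $0$. Then $G$ maps every horodisk at $\zeta$ into itself. In particular $G$ has no attracting fixed point in the interior.

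\emph{The Stieltjes representation.} Let $D$ be holomorphic on $\HH$ with $\im D\le0$. Suppose it extends holomorphically across $]y_1,\infty[$ with positive values there. Then
\[
D(y)=D_\infty+\int_{]-\infty,y_1]}\frac{d\nu(s)}{y-s}
\]
with $D_\infty\ge0$ and $\nu\ge0$. Consequently $(y-y_1)D(y)$ is non-decreasing on $]y_1,\infty[$.

Finally we record a formula for continued fractions. Let $p/q$ be the value of the admissible word $b_1\dots b_n$. Let $x\in\,]-\frac12,\frac12[$ be irrational with the sign of $b_n$. Then there is a unique $\theta$ whose expansion begins with this word and has $x_n=x$. By induction on $n$,
\begin{equation}\label{cf}
q^2(\theta-p/q)=\frac{x}{1+\beta_nx},\qquad\text{where }\beta_0=0,\quad\beta_j=\frac1{b_j-\beta_{j-1}},
\end{equation}
and $1/q=|\beta_1\cdots\beta_n|$. Since $\beta_j$ has the sign of $b_j$, admissibility gives $|\beta_j|\le2/3$. If two words have the same letter in some position, then the difference of their $\beta$'s is multiplied there by at most $4/9$. If $b_j\to\pm\infty$, then $\beta_j\to0$. Hence, when $p/q\to\bb$, we have $q\to\infty$, and $\beta_n$ converges to a number $\beta(\bb)$ which depends only on $\bb$.

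\subsection{Proof of Theorem \ref{reverse}: the postcritically finite case}

If $P$ is conjugate to $z^2$, then $|\mu|=2^m$, so we exclude this polynomial. In both cases of the theorem we use a compact set $A$ such that
\[
v\in A,\qquad P(A)\subset A,\qquad P^{-1}(A)\ne A,
\]
and $X=\C\setminus A$ is connected and hyperbolic. In case (i), $A$ is the orbit of $v$. In case (ii) it is defined in the next subsection. The repelling cycle $(z_i)_{i\in\Z/m}$ will either lie in $X$ or consist of punctures of $X$. Lemmas~\ref{push} and \ref{links} use nothing else.

If $z_i\in X$, let $\pi_i:\D\to X$ be a universal covering with $\pi_i(0)=z_i$. If $z_i$ is a puncture, let $\pi_i:\D\setminus\{0\}\to X$ be the covering associated with a small loop around $z_i$, extended by $\pi_i(0)=z_i$. In either case $\pi_i'(0)\ne0$. Since $P:P^{-1}(X)\to X$ is a covering and $P^{-1}(X)\subsetneq X$, there are holomorphic maps $g_i:\D\to\D$ with
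\[
g_i(0)=0,\qquad P\circ\pi_i\circ g_i=\pi_{i+1},
\]
and none of them is onto. Write $|g_i'(0)|=1-\eps_i$. The product of the $g_i'(0)$ is $1/\mu$, so
\[
\eps:=\sum_i\eps_i\le\log|\mu| .
\]
Write $g_i(\zeta)=\omega_i^{-1}\zeta h_i(\zeta)$ with $|\omega_i|=1$ and $h_i(0)=1-\eps_i$. As $|h_i|<1$, the function $u_i=\re(1-h_i)$ is positive and harmonic with $u_i(0)=\eps_i$. The Herglotz formula gives $|1-h_i(\zeta)|\le2\eps_i/(1-|\zeta|)$.

The first lemma says that points at distance $d\gg\sqrt\eps$ from the unit circle can be pushed forward, and that on average they move very little towards the circle.

\begin{lemma}\label{push}
(a) Let $a\in\D\setminus\{0\}$ and $d=1-|a|$, and suppose $\eps<d^2/16$. Then for each $i$ there is $a^+\in\D$ with $g_i(a^+)=a$, hence with $\pi_{i+1}(a^+)=P(\pi_i(a))$, and
\[
|a|<|a^+|\le|a|+6|a|\,u_i(\omega_ia).
\]
(b) For each $i$ let $E_i$ be a set of points $a$ with $d/2\le1-|a|\le d$, with at most $N$ points in any disk of radius $d$. Then
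\[
\sum_i\sum_{a\in E_i}u_i(\omega_ia)\le CN\eps/d .
\]
\end{lemma}

\begin{proof}
(a) On the disk $|\zeta-\omega_ia|\le d|a|/2$ we have $|\zeta|\le2|a|$ and $1-|\zeta|\ge d/2$. So $|\zeta h_i(\zeta)-\zeta|\le8\eps|a|/d<d|a|/2$ there, and Rouch\'e's theorem gives $a^+$ in this disk. By Harnack's inequality
\[
0<|a^+|-|a|=|a^+|(1-|h_i(a^+)|)\le2|a|\,u_i(a^+)\le6|a|\,u_i(\omega_ia).
\]
(b) The value $u_i(\omega_ia)$ is the mean of $u_i$ on $\D(\omega_ia,d/4)$. These disks have overlap at most $N$ and lie in $\{\zeta\in\D:1-|\zeta|<2d\}$. The integral of $u_i$ over this set is at most $4\pi d\eps_i$.
\end{proof}

Let $r=1-\delta$ be the largest radius such that the $\pi_i$ are injective on $\D(0,r)$ with pairwise disjoint images.

\begin{lemma}\label{links}
$\delta^2\le C\eps$.
\end{lemma}

\begin{proof}
Call \emph{link} a non-constant oriented geodesic $\gamma$ of $X$ from some $z_i$ to some $z_j$, with $i=j$ allowed. It can be written uniquely as $\pi_i([0,a])\cup\pi_j([b,0])$ with $|a|=|b|$. Put $a(\gamma)=a$ and $|\gamma|=|a|$. Thus $b=a(\gamma^{-1})$.

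In the universal cover of $X$, the sets $\pi_i(\D(0,r'))$ lift to unions of balls of equal radius, or of horoballs. Two of these meet precisely when both contain the point $a(\gamma)$ of the link joining their centers. This gives the following three facts.

\begin{enumerate}
\item If $\pi_i(a)=\pi_j(b)$ and $(i,a)\ne(j,b)$, then $\pi_i([0,a])\cup\pi_j([b,0])$ is homotopic in $X$ to a link $\gamma$ with $|\gamma|\le\max(|a|,|b|)$.
\item $r=\min|\gamma|$.
\item Call $\gamma$ \emph{short} if $|\gamma|\le r(1+\delta/16)$. For distinct short links starting at the same $z_i$, the arguments of the points $a(\gamma)$ differ by at least $c\delta$.
\end{enumerate}

We check the third. In the case of balls let $R$ be the hyperbolic radius of $\D(0,r)$. The far ends of the two lifted links are at distance between $2R$ and $2R+r/2$ from $0$, and at least $2R$ from each other. So the angle $\varphi$ between the links satisfies
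\[
\sin(\varphi/2)\ge\frac{\sinh(R-r/2)}{\sinh2R}\ge c\delta .
\]
In the case of punctures put $\zeta=e^{2\pi iz}$ and $r=e^{-2\pi h}$, so that $\delta\le2\pi h$. The two links end at the base points of disjoint horoballs in $\HH$ of Euclidean diameter at least $h/2$. These points are at least $h/2$ apart modulo $1$.

Now suppose that $\eps\le c_1\delta^2$ with $c_1$ small. Let $\gamma$ be a short link from $z_i$ to $z_j$, with $a,b$ as above. Lemma~\ref{push}(a) gives $a^+$ and $b^+$ with $\pi_{i+1}(a^+)=\pi_{j+1}(b^+)$ and $(i+1,a^+)\ne(j+1,b^+)$. By Fact 1 they define a link $\gamma^+$ with
\begin{equation}\label{incr}
|\gamma^+|\le|\gamma|+Cr\big(u_i(\omega_ia)+u_j(\omega_jb)\big).
\end{equation}

We claim that $|\gamma^+|>|\gamma|$. The path $\pi_{i+1}([0,a^+])\cup\pi_{j+1}([b^+,0])$ has the lift $\pi_ig_i([0,a^+])\cup\pi_jg_j([b^+,0])$ under $P$, and this lift is homotopic to $\gamma$. Hence $\gamma^+$ also has a lift from $z_i$ to $z_j$ homotopic to $\gamma$. If $a',b'$ are the two points associated with $\gamma^+$, that lift is $\pi_ig_i([0,a'])\cup\pi_jg_j([b',0])$. By Fact 1 and the Schwarz lemma,
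\[
|\gamma|\le\max(|g_i(a')|,|g_j(b')|)<|\gamma^+| .
\]

Start from a link with $|\gamma|=r$ and iterate $\gamma\mapsto\gamma^+$ as long as the links are short. By the claim they are all distinct. Apply Fact 3 and Lemma~\ref{push}(b) to these links and to their inverses. The increments in \eqref{incr} then add up to at most $Cr\eps/\delta\le Cc_1r\delta$, which is less than $r\delta/16$ if $c_1$ is small. So the iteration never stops and yields infinitely many short links. This contradicts Fact 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reverse} in case (i)]
Let $d=C\sqrt\eps$, with $C$ so large that $d\ge\delta$. If $d>1/2$, then $\eps\ge c$ and we are done. Otherwise the $m$ disks $\pi_i(\D(0,1-d))$ are embedded and disjoint, and each has hyperbolic area at least $1/d$. The area of $X$ is $2\pi(n-1)$. Hence $m/d\le2\pi n$, and $\log|\mu|\ge\eps\ge c(m/n)^2$.
\end{proof}

\subsection{Proof of Theorem \ref{reverse}: the parabolic case}

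Here $X$ will have infinite area. We show that the disks $\pi_i(\D(0,1-d))$ stay in a part of area $O(n)$.

Number the components of the immediate basin so that $P^{j-1}(v)\in B_j$ for $1\le j\le n$. The attracting Fatou coordinate of $P^n$ on $B_1$, normalized to vanish at $v$, is a branched covering of $\C$ with critical values $-1,-2,\dots$. Its inverse on the petal therefore yields univalent maps $\psi_j:\C\setminus\,]-\infty,-1]\to B_j$ with
\[
\psi_1(0)=v,\qquad P\circ\psi_j=\psi_{j+1}\ \ (j<n),\qquad P(\psi_n(x))=\psi_1(x+1).
\]
Let $A$ be the union of the closures of the arcs $\psi_j([0,\infty[)$. These arcs end on the parabolic cycle and are otherwise disjoint. So $A$ has the properties required above, and the repelling cycle lies in $X$.

Let $\chi$ be a lift of $\psi_j|_{\HH}$ or of $\psi_j|_{-\HH}$ to the universal cover of $X$. Its boundary values on $]0,\infty[$ run through an open arc $J$ of the circle at infinity, a lift of one side of the $j$-th arc. Let $\Pi_\chi$ be the hyperbolic half-plane bounded at infinity by $J$. Remove from $X$ the projections of all the $\Pi_\chi$. What remains is a surface $X_0$ bounded by $2n$ geodesics, with $2n$ ideal vertices and Euler characteristic at least $1-n$. By Gauss--Bonnet,
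\begin{equation}\label{area}
\operatorname{area}(X_0)\le4\pi n .
\end{equation}
The two signs are symmetric, so we write the argument for $\HH$. Put
\[
\Sigma=\{x:0<\arg x\le\pi/4\}.
\]

\begin{lemma}\label{fat}
(a) For $x\in\Sigma$, the hyperbolic disk of radius $c_2$ about $\chi(x)$ is contained in $\chi(\HH)$, where $c_2>0$ is absolute.

(b) Every point of $\Pi_\chi$ is within hyperbolic distance $C$ of $\chi(\Sigma)$.
\end{lemma}

\begin{proof}
Model the universal cover by $\HH$, with $J=\,]0,\infty[$. Then $\Pi_\chi$ is the first quadrant. By reflection, $\chi$ extends to a univalent map of $\C\setminus\,]-\infty,0]$ which omits $0$ and is an increasing bijection of $]0,\infty[$. By Koebe's theorems, for $x\in\Sigma$,
\begin{equation}\label{koebe}
\im\chi(x)\asymp|\chi(x)-\chi(|x|)|\asymp|\chi'(x)|\im x\asymp\chi'(|x|)\im x .
\end{equation}
Together with the one-quarter theorem this gives (a).

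For (b) it suffices to prove that $x\chi'(x)\asymp\chi(x)$ for $x>0$. Indeed \eqref{koebe} then shows that $\chi(x)e^{i\varphi}$ and $\chi(xe^{i\varphi/2})$ are at bounded distance for $0<\varphi\le\pi/2$. The bound $x\chi'(x)\le4\chi(x)$ is the one-quarter theorem, so we need only the lower bound.

The lift $\chi$ continues through $]-1,0[$ to the lower half-plane, where it parametrizes the side adjacent to $J$ at $0$. By reflection $w\mapsto\chi(w^2)$ is therefore univalent on $\C\setminus\pm i[1,\infty[$, and it vanishes at $0$. Koebe's theorem gives $x\chi'(x)\asymp\chi(x)$ for $0<x\le4$. In particular the numbers $y_k=\chi(k)$ satisfy $y_2\ge(1+c)y_1$.

For large $x$ we use the dynamics. Let $G:\HH\to\HH$ be the lift of $P^{-n}$ with $G(\chi(x+1))=\chi(x)$. As $x\to\infty$ along the ray $\arg x=\pi/4$, we have $\chi(x)\to\infty$, and the hyperbolic distance from $\chi(x+1)$ to $\chi(x)$ tends to $0$. By Julia's lemma $\im G(y)\ge\im y$. So the Stieltjes representation applies to $D(y)=y-G(y)$, which is positive on $]y_1,\infty[$.

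Put $e_k=y_k-y_1$. Since $D(y_k)=e_k-e_{k-1}$, the sequence $e_k(e_k-e_{k-1})$, $k\ge2$, is non-decreasing. Hence
\[
e_k^2\le2\sum_{l=2}^ke_l(e_l-e_{l-1})\le2k\,e_k(e_k-e_{k-1}),
\]
that is, $y_k-y_{k-1}\ge e_k/(2k)\ge c\,y_k/k$. By Koebe's theorem $x\chi'(x)\ge c\chi(x)$ for $x\ge2$.
\end{proof}

\begin{lemma}\label{avoid}
If, in one of the coverings $\pi_i$, the disk $\D(0,1-d)$ meets some $\Pi_\chi$, then $d^2\le C\eps$.
\end{lemma}

\begin{proof}
Say $i=0$. By Lemma~\ref{fat}(b) there is $a_0\in\D$ with $\pi_0(a_0)\in\psi_j(\Sigma)$ for some $j$, and with $d_0:=1-|a_0|\ge cd$. We have $a_0\ne0$, because $z_0$ is in the Julia set. Suppose $\eps\le c_3d_0^2$ with $c_3$ small. Define $a_{k+1}=a_k^+$ by Lemma~\ref{push}(a), with index $k$ modulo $m$, as long as $1-|a_k|\ge d_0/2$. As $\Sigma+1\subset\Sigma$,
\[
\pi_k(a_k)=P^k(\pi_0(a_0))=\psi_{j_k}(x_k)\qquad\text{with }x_k\in\Sigma .
\]

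We claim that if $k<l$ and $k\equiv l$ modulo $m$, then $a_k$ and $a_l$ are at hyperbolic distance at least $c_2$. Suppose not, and let $\chi$ be the lift of $\psi_{j_k}|_\HH$ with $\chi(x_k)=a_k$. By Lemma~\ref{fat}(a), $a_l\in\chi(\HH)$. Hence $l-k=Nn$ for an integer $N$, and $a_l=\chi(x_k+N)$. The map $g=g_k\circ\dots\circ g_{l-1}$ is a lift of $P^{-Nn}$ sending $a_l$ to $a_k$. By uniqueness of lifts, $g(\chi(x+N))=\chi(x)$ for all $x\in\HH$. Letting $x\to\infty$ along $\arg x=\pi/4$, Julia's lemma shows that $g$ has no attracting fixed point in $\D$. But $0$ is one. This proves the claim.

By the claim and Lemma~\ref{push}, the increments $|a_{k+1}|-|a_k|$ add up to at most $C\eps/d_0$, which is less than $d_0/2$ if $c_3$ is small. So the sequence is infinite and stays in a compact subset of $\D$. This contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reverse} in case (ii)]
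Let $d=C\sqrt\eps$ with $C$ large. We may assume $d\le1/2$. By Lemmas~\ref{links} and \ref{avoid}, the disks $\pi_i(\D(0,1-d))$ are embedded, disjoint and contained in $X_0$. By \eqref{area}, $m/d\le4\pi n$, and we conclude as in case (i).
\end{proof}

\subsection{The uniform multiplier relation at satellite bifurcations}\label{relation}

\begin{proof}[Proof of Proposition \ref{step}]
Let $c_0<1$ be half the constant of Theorem~\ref{reverse}, which we may take to be at most $1$. Write $P=P_{\lambda(w)}$.

(a) If two of the points coincide, the orbit of $v$ has at most $Nms$ points. The marked cycle has non-zero multiplier, so it is repelling. Theorem~\ref{reverse} gives $\re w\ge2c_0/(Ns)^2$, that is $\re\tau\ge2c_0/N^2$.

(b) We first show that $P^{ms}$ has no multiple fixed point when $0<|\tau|<2c_0$. Such a point would lie on a parabolic cycle whose immediate basin has at most $ms$ components. If $\re w>0$, Theorem~\ref{reverse} gives $\re\tau\ge2c_0$. If $\re w\le0$, the marked cycle is the only non-repelling cycle. Then $e^{sw}=e^{\tau/s}=1$, and so $\tau=0$.

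At $\tau=0$ the marked cycle is a non-degenerate parabolic cycle. For small $\tau\ne0$ a single cycle of period $ms$ splits off from it. Its multiplier $\rho$ is holomorphic in $\tau$, and
\[
\Log\rho=-\tau+O(\tau^2).
\]
This is the first term of \eqref{LP}, which is proved for all such bifurcations in \cite{LP1}; see also \cite{GM}.

By the first paragraph this cycle continues holomorphically, as a set, over the punctured disk $0<|\tau|<2c_0$, and $\rho\ne1$ there. Also $\rho\ne0$, by the proof of (a). Hence $\rho=e^L$, where $L$ is holomorphic for $|\tau|<2c_0$, vanishes at $0$, and omits $2\pi i$ and $4\pi i$. By Schottky's theorem $|L|\le C$ for $|\tau|\le c_0$. Since $L'(0)=-1$, the Schwarz lemma gives $|L(\tau)+\tau|\le C|\tau|^2$. The inverse branch $\sigma$ then exists on a disk of absolute radius $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{normal}]
Let $H^0=H_{p/q},H^1,\dots,H^l=H^\sss_{p/q}$ be the successive components, and let $\lambda^a:\D\to H^a$ be their inverse multiplier maps.

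Apply Proposition~\ref{step} to $\lambda(w)=e^w$ with $m=1$ and $r/s=p/q$, so that $\tau=t$. This gives maps $L^0,\sigma^0$ with
\[
t_{p/q}(e^w)=\sigma^0(w)\qquad\text{for }|w|<\kappa,\ \re w<0 .
\]
This formula extends $\lambda^0$ to $U$. For $w\in W=\D(0,\kappa)\setminus\{0\}$, the polynomial with parameter $\lambda^0(e^w)$ has a marked cycle of period $q$ and multiplier $e^w$.

As $0<|2\pi r_1/s_1|\le\kappa/2$, the set $W$ contains $\D(2\pi ir_1/s_1,s_1^{-2})$. So Proposition~\ref{step} applies again. Inductively we obtain maps $L^a,\sigma^a$ and extensions
\begin{equation}\label{chain}
\lambda^a(e^w)=\lambda^{a-1}\Big(\exp\big(2\pi ir_a/s_a+\sigma^a(w)/s_a^2\big)\Big),\qquad|w|<\kappa .
\end{equation}
Thus $t^\sss_{p/q}$ extends to $U$ and is bounded by $1$ on $\{e^w:|w|<\kappa\}$. It is univalent on $\D$, so Koebe's theorem makes the family locally bounded on $\D$ as well. Every limit of the maps $\sigma^a$ is univalent, since its derivative at $0$ is $-1$. By \eqref{chain} no limit of the maps $t^\sss_{p/q}$ is constant. By Hurwitz's theorem every limit is univalent on $\D$.
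\end{proof}

\subsection{Proofs of Propositions \ref{read} and \ref{unique}}

\begin{proof}[Proof of Proposition \ref{read}]
On the Fatou component containing $v$, the map $P^m$ is conformally conjugate to the Blaschke product $\zeta(\zeta+\rho)/(1+\bar\rho\zeta)$ on $\D$. Hence $v_j=h(\zeta_j(\rho))$, where $h$ is univalent on $\D$ and $\zeta_j(\rho)$ is the orbit of the critical value of the Blaschke product. The points $\zeta_j(\rho)$ are distinct and continuous in $\rho$. Uniformly on $K$ they satisfy $\zeta_j\to0$ and $\zeta_{j+1}/\zeta_j\to\rho$. The ratios in the statement do not change if we normalize $h$ by $h(0)=0$ and $h'(0)=1$. Both assertions now follow from the compactness of this class of univalent maps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
For the sequence $p_k/q_k$ we use the objects $L_k^a,\sigma_k^a,\lambda_k^a$ of the proof of Corollary~\ref{normal}, for $0\le a\le l$. We regard $R_j^{q_k}$ in two ways:
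\begin{itemize}
\item as a function $F^a_{j,k}$ of the coordinate $\tau$ at the root of $H^a$;
\item as a function $G^a_{j,k}=R_j^{q_k}\circ\lambda_k^a$ of the multiplier $\rho\in\D\setminus\{0\}$.
\end{itemize}

By Proposition~\ref{step}(b) there is an absolute disk $V=\D(c,c)$, tangent to the imaginary axis at $0$, on which
\[
\re L_k^a<0,\qquad|L_k^a|<\kappa,\qquad\sigma_k^a\circ L_k^a=\mathrm{id}.
\]
So $V$ consists of parameters in $H^a$ other than the center. Similarly, for $a\ge1$, points $\tau$ with $\re\tau<0$ correspond to parameters in $H^{a-1}$. Explicitly,
\begin{align}
F^a_{j,k}(\tau)&=G^a_{j,k}\big(e^{L^a_k(\tau)}\big)&&\text{for }\tau\in V,\label{right}\\
F^a_{j,k}(\tau)&=G^{a-1}_{j,k}\big(e^{2\pi ir_a/s_a+\tau/s_a^2}\big)&&\text{for }a\ge1,\ |\tau|<1,\ \re\tau<0.\label{left}
\end{align}

\emph{Limits exist and are non-degenerate.} For $j\ge2$ let $\Omega_j=V\cup\D(0,c_0/j^2)$. This is a connected domain which does not depend on $k$. The critical orbit is infinite for $\tau\in V$ and for $\rho\in\D\setminus\{0\}$. Together with Proposition~\ref{step}(a), this shows that the functions
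\[
F^a_{0,k}=0,\quad F^a_{1,k}=1,\quad F^a_{2,k},\ \dots,\ F^a_{j,k}
\]
take distinct finite values at each point of $\Omega_j$. The same holds for the $G^a_{j,k}$ on $\D\setminus\{0\}$. By Montel's theorem we may pass to a subsequence along which all these functions converge in the spherical metric, and the $L^a_k$ and $\sigma^a_k$ converge too. Denote the limits by $F^a_j,G^a_j,L^a,\sigma^a$. As $L^a$ is not constant, $\re L^a<0$ on $V$. So \eqref{right} and \eqref{left} pass to the limit.

By Proposition~\ref{read} the $G^0_j$ take distinct finite values at each point. By Hurwitz's theorem, this property holds on all of a connected domain once it holds on an open subset. Hence \eqref{right} and \eqref{left} pass it on, successively, to all the $F^a_j$ and $G^a_j$.

We do the same for $P_k/Q_k$, and mark the resulting limits with a tilde.

\emph{The limits agree at the first root.} The last letters of $p_k/q_k$ and $P_k/Q_k$ have one and the same sign for all large $k$. Fix $j$, and let $x$ be a small irrational number with this sign. Let $\theta_k$ be the number whose expansion is the word of $p_k/q_k$ followed by the expansion of $x$. Define $\tilde\theta_k$ from $P_k/Q_k$ in the same way. By \eqref{cf}, the $\tau$-coordinates of both $e^{2\pi i\theta_k}$ and $e^{2\pi i\tilde\theta_k}$ converge to
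\[
\tau(x)=\frac{2\pi ix}{1+\beta(\bb)x}\in\D(0,c_0/j^2).
\]
The two sequences have the same limiting bi-infinite word. So Theorem~\ref{rigid} gives $F^0_j(\tau(x))=\tilde F^0_j(\tau(x))$. The points $\tau(x)$ accumulate at $0$, and therefore $F^0_j=\tilde F^0_j$ on $\Omega_j$.

\emph{Induction.} Suppose that $F^a_j=\tilde F^a_j$ on $\Omega_j$ for all $j$. Let $S=s_1\cdots s_a$, with $S=1$ for $a=0$, so that $H^a$ has period $Sq_k$. Fix $\tau\in V$; it lies in every $\Omega_j$. The multipliers $e^{L_k^a(\tau)}$ stay in a compact subset of $\D\setminus\{0\}$. By the uniformity in Proposition~\ref{read} we may exchange the limits in $j$ and $k$, which gives
\[
e^{L^a(\tau)}=\lim_{j\to\infty}\frac{F^a_{(j+2)S}(\tau)-F^a_{(j+1)S}(\tau)}{F^a_{(j+1)S}(\tau)-F^a_{jS}(\tau)} .
\]
The denominators do not vanish, by non-degeneracy. The same formula holds with tildes. Hence $e^{L^a}=e^{\tilde L^a}$ on $V$, and so on $\D(0,c_0)$. It follows that $L^a=\tilde L^a$ and $\sigma^a=\tilde\sigma^a$.

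By \eqref{right}, $G^a_j=\tilde G^a_j$ on an open set, hence on $\D\setminus\{0\}$. If $a<l$, then \eqref{left} gives $F^{a+1}_j=\tilde F^{a+1}_j$ on the left half of $\D(0,c_0/j^2)$, hence on $\Omega_j$. This completes the induction.

Thus $\sigma^a=\tilde\sigma^a$ for all $a\le l$. By \eqref{chain} the limits of $t^\sss_{p_k/q_k}$ and $t^\sss_{P_k/Q_k}$ agree near $\rho=1$, and therefore on $U$.
\end{proof}

\subsection{Proof of Corollary \ref{laws}}

(a) Put $\mathfrak c(\bb)=t_\bb(0)$ and $\mathfrak r(\bb)=|t_\bb'(0)|$, and define $\mathfrak a(\bb)$ by
\[
t_\bb(e^w)=-w-\mathfrak a(\bb)w^2+O(w^3).
\]
The three formulas follow from Theorem~\ref{main}, from $\lambda=\omega_{p/q}e^{t/q^2}$, and from \eqref{LP}. The map $t_\bb$ is univalent on $\D$ with $\re t_\bb\ge0$. Hence $\mathfrak r>0$, and $\re t_\bb>0$ on $\D$. Finally $\re\mathfrak a\ge1/4$ follows from the inequality $\re\Res_{p/q}\ge q/4$ of Buff and Epstein \cite{BE}.

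(b) By Corollary~\ref{normal}, the quotient $\Res_{p/q}/q$ is bounded, and the remainder in \eqref{LP} is uniformly $O(|\Log\rho|^3)$. With the Buff--Epstein inequality this gives
\begin{equation}\label{horo}
\re t_{p/q}(e^w)\ge c|w|^2\qquad\text{for }\re w\le0,\ |w|\le c .
\end{equation}
Choose $\kappa'$ so that \eqref{horo} applies whenever $\rho=e^w\in\overline\D$ and $|\rho-1|\le\kappa'$.

If (b) failed for some $\eta$, compactness would give sequences of counterexamples $p_k/q_k$ and $P_k/Q_k$ converging to the same word $\bb$. By Theorem~\ref{main} both sequences of maps converge to $t_\bb$. So the hyperbolic distance tends to $0$ uniformly for $|\rho|\le1-\eta$. The two maps agree to first order at $\rho=1$, so their difference at $\rho=e^w$ is $o(1)|w|^2$, uniformly for small $w$. By \eqref{horo} the hyperbolic distance tends to $0$ uniformly near the root as well. This is a contradiction.\qed

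\end{document}
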